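\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\C}{{\bf C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\medskip}
\newcommand{\stmt}[1]{\medskip\noindent{\bf #1}}

\title{Effective birationality for tensor invariants\\ of symplectic and odd orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For the symplectic and odd orthogonal groups, we show that the invariants of
degree eight define a birational map on every quotient of a product of flag
varieties, whatever the rank, the weights and the number of factors.
Consequently a single tensor product multiplicity bounds the degree of the
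stretching function.
\end{abstract}

\head{\S 0. Introduction}

Let $G$ be $Sp(2n,\C)$ or $SO(2n+1,\C)$, and let $\lambda^1,\dots,\lambda^s$
be dominant weights of $G$. Denote by ${\bf V}_\lambda$ the irreducible
representation of highest weight $\lambda$, and by $P_i$ the stabilizer of the
highest weight line in ${\bf V}_{\lambda^i}$. The variety $X=\prod_iG/P_i$
carries an ample $G$-line bundle $L$ with
$H^0(X,L^t)=\bigotimes_i{\bf V}_{t\lambda^i}^*$. The stretched multiplicity is
$$m(t)=\dim H^0(X,L^t)^G=\dim\,({\bf V}_{t\lambda^1}\otimes\cdots\otimes
{\bf V}_{t\lambda^s})^G.\eqno(0.1)$$

Assume that $m(t)>0$ for some $t>0$, and set
$$M={\rm Proj}\bigoplus_{t\geq0}H^0(X,L^t)^G.\eqno(0.2)$$
This projective variety is the reduction at $0$ of a product of coadjoint
orbits, and is in general singular. For large $t$ the function $m$ is a
quasi-polynomial of degree $\dim M$.

We consider two questions. Is there a power of $L$, independent of $n$, $s$ and
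the weights, whose invariant sections separate the general points of $M$? Is the
degree of $m$ bounded in terms of one of its values, with the same uniformity?
The following result answers both.

\stmt{Theorem 0.1.} {\it The linear system $H^0(X,L^8)^G$ maps $M$
birationally onto its image. In particular,}
$$\deg m\leq m(8)-1.\eqno(0.3)$$

The Newell--Littlewood number $N_{\lambda,\mu,\nu}$ is the multiplicity (0.1)
for $Sp(2n)$ as soon as $n$ is large compared with the lengths of the three
partitions (see [KT], [GOY]). Stretching does not change these lengths, so we get

\stmt{Corollary 0.2.} {\it If $t\mapsto N_{t\lambda,t\mu,t\nu}$ does not vanish
for all $t>0$, then its degree is less than $N_{8\lambda,8\mu,8\nu}$.}

\medskip
The second question comes from the general linear group. There $m(1)=1$ forces
degree $0$ (Fulton's conjecture, proved in [KTW]), and $m(1)=2$ forces degree $1$
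([I], [Sh]). King, Tollu and Toumazet [KTT] conjectured that each value of $m(1)$
allows only finitely many functions $m$, which requires a bound on the degree.
Garber, Pak and Slonim [GPS] recently proved this for Kostka numbers.

Outside type $A$, Fulton's statement is false, and some dilation is needed in
(0.3); see Section 3c). The rank-independent results known to us for these groups
are the saturation theorems of [KM], [BK], [Sa], and a geometric form of
Fulton's conjecture [BKR]. As to the first question, the effective results for
determinantal line bundles in [EP] and [BDF] concern all points of the moduli
space, but their exponents grow with the rank or the dimension vector.

The proof also covers $Spin(2n+1)$, with $16$ in place of $8$, and $SL(N)$, with
$4$. It does not cover $SO(2n)$. We bound the degree of $m$, and do not prove the
finiteness statement of [KTT].

In Section 1 we recall the facts about quivers that we need, and state a
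reconstruction theorem for quiver representations. Section 2 proves it. In
Section 3 we show that it applies to general isotropic flags, and deduce
Theorem 0.1.

\head{\S 1. Determinantal semi-invariants}

Let $Q$ be a finite quiver without oriented cycles. An arrow $a$ goes from $ta$
to $ha$. Let $R(\alpha)$ be the space of complex representations of dimension
vector $\alpha$, with the action of $GL(\alpha)=\prod_xGL(\alpha_x)$. We call
$\alpha$ sincere if all $\alpha_x>0$. For $V\in R(\alpha)$, $W\in R(\beta)$, put
$$C^0(V,W)=\bigoplus_x\Hom(V_x,W_x),\qquad
C^1(V,W)=\bigoplus_a\Hom(V_{ta},W_{ha}),$$
$$d^V_W:C^0(V,W)\to C^1(V,W),\qquad
f\mapsto(W_af_{ta}-f_{ha}V_a)_a.\eqno(1.1)$$
The kernel is $\Hom(V,W)$ and the cokernel is $\Ext(V,W)=\Ext^1(V,W)$. Their
dimensions are written $\hom$ and $\ext$, and the Euler form is
$\la\alpha,\beta\ra=\hom-\ext$. Inside the brackets a representation stands for
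its dimension vector. The functor $\Ext$ is right exact in each variable. A
homomorphism $f:V\to W$ induces $f_*:\Ext(V,V)\to\Ext(V,W)$.

Let $\tau$ be the Auslander--Reiten translation [ARS]. There is a natural
isomorphism $\Ext(V,W)^*=\Hom(W,\tau V)$. For $f:V'\to W$ and $g:W\to\tau V$, it
identifies $g\circ f$ with the linear form $\eta\mapsto g(f\eta)$ on
$\Ext(V,V')$.

Suppose now that $\la\alpha,\beta\ra=0$. Set $c(V,W)=\det d^V_W$, and let
$\Theta_W(\alpha)\subset R(\alpha)$ be the zero scheme of $c(\cdot,W)$. The
function $c$ is multiplicative, in adapted bases and up to sign, on short exact
sequences in either variable whose terms have Euler form zero with the other.
The adjugate of $d^V_W$ vanishes if $\hom(V,W)\geq2$. If $\hom(V,W)=1$, it equals
$f\otimes g$, where $f$ spans $\Hom(V,W)$ and $g$ spans $\Hom(W,\tau V)$; the
derivative of $c(\cdot,W)$ is then $\eta\mapsto-g(f\eta)$. Hence
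$$V\hbox{ is a smooth point of the hypersurface }\Theta_W(\alpha)
\iff\hom(V,W)=1,\ f_*\neq0.\eqno(1.2)$$
The last condition is equivalent to $g\circ f\neq0$.

Fix $\beta$. A representation $K$ is {\it nonnegative} (resp.\ {\it positive}) if
$\la K',\beta\ra\geq0$ (resp.\ $>0$) for all nonzero subrepresentations
$K'\subset K$. Both conditions are open. When $\la\alpha,\beta\ra=0$, we call
$V\in R(\alpha)$ {\it semistable} if it is nonnegative, and {\it stable} if it is
nonzero and all its proper subrepresentations are positive. The semistable locus
is denoted by $R^{ss}(\alpha)$. In the other variable, $W$ is
{\it $\alpha$-semistable} if $\la\alpha,W\ra=0$ and $\la\alpha,U\ra\leq0$ for all
$U\subset W$. It is {\it $\alpha$-stable} if the inequality is strict for
$0\neq U\neq W$. If $c(V,W)\neq0$, then $V$ is semistable and $W$ is
$\alpha$-semistable.

We use the following results.

\medskip
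(A) ([DW1], [SV]) The semi-invariants on $R(\beta)$ are spanned by the functions
$c(V,\cdot)$, and those on $R(\alpha)$ by the functions $c(\cdot,W)$. The weight
space $\la\alpha,\cdot\ra$ in $\C[R(\beta)]$ and the weight space
$-\la\cdot,\beta\ra$ in $\C[R(\alpha)]$ have the same dimension
$\alpha\circ\beta$.

(B) ([DW2, Theorem 2.22], after Belkale) If $\alpha\circ\beta=1$, then
$(t\alpha)\circ\beta=1$ for all $t\geq1$.

(C) ([S2, Theorem 3.3]) Every representation of dimension $\alpha$ has a
subrepresentation of dimension $\kappa$ if and only if $\Ext(K,I)=0$ for general
$K\in R(\kappa)$, $I\in R(\alpha-\kappa)$. By taking direct sums, the same then
holds for $t\alpha$ and $t\kappa$.

(D) ([S1]) Let ${\rm End}(E)=\C$ and $\Ext(E,E)=0$. The category
$${}^\perp E=\{V:\Hom(V,E)=\Ext(V,E)=0\}$$
is equivalent to the category of representations of a quiver $Q'$ without
oriented cycles, with one vertex less. The equivalence is exact and preserves
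$\Ext$. It identifies the open set ${}^\perp E\cap R(\alpha)$, if nonempty, with
$GL(\alpha)\times^{GL(\alpha')}R(Q',\alpha')$.

(E) ([K]) The quotient of $R^{ss}(\alpha)$ by $GL(\alpha)$ is projective, so
invariant regular functions on $R^{ss}(\alpha)$ are constant. The same holds in
the other variable, and nonisomorphic stable representations give distinct points
of the quotient.

\medskip
Call $W$ {\it transverse} if $\Ext(U,W/U)=0$ for every subrepresentation
$U\subset W$.

\stmt{Theorem 1.1.} {\it Let $\beta$ be sincere, let $W\in R(\beta)$ be
transverse, and suppose that $\la\alpha,\beta\ra=0$ and
$R^{ss}(\alpha)\neq\emptyset$. Then $c(\cdot,W)\neq0$ on $R(\alpha)$. Let
$W'\in R(\beta)$ be arbitrary. If $c(\cdot,W')$ is a nonzero multiple of
$c(\cdot,W)$ on $R(4\alpha)$, then the same holds on $R(t\alpha)$ for every
$t\geq1$.}

\head{\S 2. A proof of Theorem 1.1}

In a), we bound the singular locus of $\Theta_W$. In b), we show that the kernels
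and cokernels of (1.1) along such a divisor see the whole of a stable
representation. In c), we read their mutual pairings from $c(\cdot,W)$ on
$R(4\alpha)$, and so recover the representation.

\head{a) The singularities of $\Theta_W$}

Throughout this subsection $W\in R(\beta)$ is transverse. We descend from a
homomorphism to its kernel, a method due to Schofield [S2] and developed by
Belkale [B] and Sherman [Sh]. Three observations are needed.

First, the variety of subrepresentations $I\subset W$ of dimension $\gamma$ has
tangent spaces $\Hom(I,W/I)$, of dimension $\la\gamma,\beta-\gamma\ra$. Given $I$
and linear surjections $f_x:\C^{\kappa_x}\to I_x$, the $V\in R(\kappa)$ for which
$f$ is a homomorphism form an affine space of codimension
$\sum_a\kappa_{ta}\gamma_{ha}$. Restriction to $\ker f$ is an affine map of this
space onto $R(\kappa-\gamma)$. Hence, for an invariant constructible set
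$B\subset R(\kappa-\gamma)$, the pairs $(V,f)$ with $V\in R(\kappa)$,
$f\in\Hom(V,W)$, $\im f$ of dimension $\gamma$ and $\ker f\in B$ form a set of
dimension at most
$$\dim R(\kappa)+\la\kappa,\beta\ra-\la\kappa-\gamma,\beta-\gamma\ra
-{\rm codim}\,B.\eqno(2.1)$$

Second, let $f:V\to W$ have kernel $K$, image $I$ and cokernel $C$. The map
$\Ext(V,V)\to\Ext(V,I)$ is onto, and $\Ext(I,C)=0$. Therefore
$${\rm coker}\,f_*=\Ext(V,C)=\Ext(K,C),
\quad\hbox{a quotient of }\Ext(K,W).\eqno(2.2)$$

Third, let $V$ be a general point of an irreducible subvariety
$Y\subset R(\kappa)$. Near $V$ the spaces $\Hom(\cdot,W)$ form a vector bundle on
$Y$, so every $f_*$ kills $T_VY$. Thus all the $f_*$ factor through the normal
space of $Y$ at $V$.

\stmt{Proposition 2.1.} {\it For every dimension vector $\kappa$ the following
hold.

{\rm(i)} A general nonnegative $V\in R(\kappa)$ satisfies $\Ext(V,W)=0$.

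{\rm(ii)} The pairs $(V,f)$ with $V\in R(\kappa)$, $0\neq f\in\Hom(V,W)$,
$\ker f$ positive and $f_*$ not surjective form a set of dimension at most
$\dim R(\kappa)+\la\kappa,\beta\ra-2$.

{\rm(iii)} The positive $V\in R(\kappa)$ with $\Ext(V,W)\neq0$ form a set of
codimension at least $2$.}

\medskip
{\it Proof.} We use induction on $\sum_x\kappa_x$, the case $\kappa=0$ being
trivial.

(i) Suppose that a general $V$ is nonnegative and has $e=\ext(V,W)>0$. The pairs
$(V,f)$ with $V$ and $f$ general form a set of dimension
$\dim R(\kappa)+\la\kappa,\beta\ra+e$, and $\im f$ has some dimension
$\gamma\neq0$. As $f_*=0$, (2.2) gives $\ext(K,C)=e$. So
$-\la\kappa-\gamma,\beta-\gamma\ra\leq e$ and $\Ext(K,W)\neq0$. Since $K$ is
nonnegative, it lies by induction in a subset of positive codimension. This
contradicts (2.1).

(ii) For such a pair, let $\gamma\neq0$ be the dimension of $\im f$. By (2.2) we
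have $\Ext(K,W)\neq0$. By (iii) for $\kappa-\gamma$, the kernel $K$ lies in a
subset of codimension at least $2$. By (i) for $\kappa-\gamma$, some
$K_0\in R(\kappa-\gamma)$ has $\Ext(K_0,W)=0$. Then $\Ext(K_0,C)=0$, so
$\la\kappa-\gamma,\beta-\gamma\ra\geq0$. Now apply (2.1).

(iii) By (i) the set is not dense. Suppose that it has a component $Y$ of
codimension $1$, and let $V\in Y$ be general. The normal space is a line, so
$f_*=0$ imposes at most $\ext(V,W)$ linear conditions on $f$. The solutions form a
space of dimension at least $\la\kappa,\beta\ra\geq1$. The resulting pairs
$(V,f)$ form a set of dimension at least $\dim R(\kappa)-1+\la\kappa,\beta\ra$,
against (ii). $\Box$

\stmt{Corollary 2.2.} {\it Let $\la\alpha,\beta\ra=0$ and
$R^{ss}(\alpha)\neq\emptyset$.

{\rm(i)} $c(\cdot,W)\neq0$ on $R(\alpha)$.

{\rm(ii)} The stable singular points of $\Theta_W(\alpha)$ have codimension at
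least $3$ in $R(\alpha)$.

{\rm(iii)} If $R(\alpha)$ contains stable points, then the stable smooth points
of $\Theta_W(\alpha)$ are dense in $\Theta_W(\alpha)\cap R^{ss}(\alpha)$. In
particular this scheme is reduced.}

\medskip
{\it Proof.} Part (i) is Proposition 2.1(i).

For (ii), let $V$ be general in a component of codimension $e\leq2$ of the stable
singular locus, and put $h=\hom(V,W)=\ext(V,W)$. There is an $f\neq0$ with $f_*$
not surjective. This follows from (1.2) if $h=1$, and is clear if $h>e$. If
$h=e=2$, take a zero of the quadratic form $f\mapsto\det f_*$, computed on the
normal space. The kernel of $f$ is positive, because $V$ is stable. We obtain a set
of pairs of dimension at least $\dim R(\alpha)-1$, against Proposition 2.1(ii).

For (iii), suppose that the general point of a component $Y$ is semistable but not
stable. Then there is $\kappa\neq0,\alpha$ with $\la\kappa,\beta\ra=0$ such that
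$Y$ lies in the irreducible closed set of representations having a
subrepresentation of dimension $\kappa$. This set is not $R(\alpha)$, so it equals
$Y$. Its general point $V$ is an extension of a general $I$ by a general $K$, both
semistable. By (i), $c(V,W)=\pm c(K,W)c(I,W)\neq0$, which is absurd. Now use (ii).
$\Box$

\head{b) A spanning lemma}

Transversality is not assumed in this subsection.

\stmt{Lemma 2.3.} {\it Let $\Omega\subset R(\alpha)$ be an invariant open set on
which all invariant regular functions are constant. Let $S$ be $\alpha$-stable,
with $c(\cdot,S)\neq0$ and $\Theta_S(\alpha)\cap\Omega\neq\emptyset$. Let $Y$ be a
dense subset of $\Theta_S(\alpha)\cap\Omega$ consisting of smooth points.

{\rm(i)} The images of the homomorphisms $V\to S$, $V\in Y$, span $S$.

{\rm(ii)} If no $V\in\Omega$ has a nonzero projective summand, then the kernels
of the homomorphisms $S\to\tau V$, $V\in Y$, have zero intersection.}

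\medskip
{\it Proof.} We prove (i) by induction on the number of vertices. We may take $Y$
invariant.

Let $S^\flat$ be the largest subrepresentation of $S$ supported on the support of
$\alpha$. Then $\Hom(V,S/S^\flat)=0$ for all $V\in R(\alpha)$. Hence
$S^\flat\neq0$ and $\la\alpha,S^\flat\ra\geq0$, so $S^\flat=S$. After deleting
vertices, we may assume that $\alpha$ is sincere.

{\it Case 1: the complement of $\Omega$ contains no divisor.} Then $c(\cdot,S)$ is
squarefree and $Y$ is dense in its zero set. Let $U$ be the span of the images,
and $\pi:S\to S/U$ the projection. The map $\pi\circ\adj d^V_S$ vanishes for
$V\in Y$. So
$$\Gamma=\pi\circ(d^V_S)^{-1}:C^1(V,S)\to C^0(V,S/U)$$
is an equivariant polynomial function of $V$. The equivariant polynomial maps
$R(\alpha)\to\Hom(V_x,V_y)$ are spanned by the maps $V\mapsto V_p$, for $p$ a path
from $x$ to $y$ (see [LP]; there are no oriented cycles). These maps are linearly
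independent, since $\alpha$ is sincere. Thus
$\Gamma(\eta)_x=\sum_{a,p}M_{a,p}\,\eta_aV_p$, where $p$ goes from $x$ to $ta$ and
the $M_{a,p}$ are constant. The identity $\Gamma\circ d^V_S=\pi$ reads
$$\sum_{a,p}M_{a,p}\,(S_af_{ta}V_p-f_{ha}V_aV_p)=\pi_xf_x.\eqno(2.3)$$
If $M_{a,p}\neq0$ with $p$ as long as possible, the term $M_{a,p}f_{ha}V_aV_p$
cannot cancel. So all $M_{a,p}$ vanish, and $\pi=0$.

{\it Case 2: the complement of $\Omega$ contains a prime divisor $\{z=0\}$.} The
semi-invariant $z$ spans its weight space, by the hypothesis on $\Omega$. By (A)
there is a dimension vector $\delta$ with $\alpha\circ\delta=1$ such that $z$ is a
multiple of $c(\cdot,E)$ for general $E\in R(\delta)$. This $E$ is
$\alpha$-stable, since otherwise $z$ would be a product of two semi-invariants of
nonzero weight. By (B), the moduli space of $\alpha$-semistable representations of
dimension $\delta$ is a point. So the orbit of $E$ is open, $\Ext(E,E)=0$, and (D)
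applies. Note that $\Omega\subset{}^\perp E$.

We have $S\not\simeq E$, since $c(\cdot,S)$ has zeros on $\Omega$. Both are
$\alpha$-stable, so $\Hom(S,E)=0$. The universal extension
$$0\to E^r\to\widetilde S\to S\to0,\qquad r=\ext(S,E),$$
therefore lies in ${}^\perp E$. For $V\in{}^\perp E$ we have
$\Hom(V,\widetilde S)=\Hom(V,S)$ and $\Ext(V,\widetilde S)=\Ext(V,S)$.

Moreover $\widetilde S$ is $\alpha$-stable in ${}^\perp E$. Indeed it is
$\alpha$-semistable. Let $0\neq U\subset\widetilde S$ lie in ${}^\perp E$, with
$\la\alpha,U\ra=0$. The image of $U$ in $S$ is $0$ or $S$. It is not $0$, because
$\Hom(U,E)=0$. So $\widetilde S/U$ is an $\alpha$-semistable quotient of $E^r$,
hence a sum of copies of $E$. It vanishes, because $\Hom(\widetilde S,E)=0$.

By (D) and (1.2), the hypotheses of the lemma hold for $\widetilde S$ on $Q'$. By
induction the images span $\widetilde S$, and so they span $S$.

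For (ii), let $D$ denote vector space duality. The functors $\tau$ and $\tau^{-1}$
operate on families. So $V\mapsto V^\sharp=D\tau V$ identifies the quotient stack
of representations of dimension $\alpha$ without projective summands with the
corresponding stack for a dimension vector $\alpha^\sharp$ of the opposite quiver.
For $U\subset S$ we have
$\la\alpha^\sharp,D(S/U)\ra=-\la\alpha,S/U\ra=\la\alpha,U\ra$, so $DS$ is
$\alpha^\sharp$-stable. Also $\Hom(V^\sharp,DS)=\Hom(S,\tau V)$. The pair $(f,g)$
in (1.2) becomes $(Dg,Df)$, so smooth points correspond to smooth points. Now
apply (i) to $DS$. $\Box$

\head{c) Recovering the representation}

{\it Proof of Theorem 1.1.} The first assertion is Corollary 2.2(i). Choose
$V_*\in R(\alpha)$ with $c(V_*,W)\neq0$. Evaluation at $V_*^4$ gives
$c(V_*,W')\neq0$. Adding copies of $V_*$, we see that $c(\cdot,W')$ is a nonzero
multiple of $c(\cdot,W)$ on $R(\alpha)$ and on $R(2\alpha)$ too. We argue by
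induction on $\sum_x\alpha_x$, and may assume $\alpha\neq0$.

\medskip
{\it Step 1: reductions.} Suppose that $R(\alpha)$ has no stable point. Then there
is $\kappa\neq0,\alpha$ with $\la\kappa,\beta\ra=0$ such that every
$V\in R(\alpha)$ has a subrepresentation of dimension $\kappa$. Both $\kappa$ and
$\alpha-\kappa$ admit semistable representations. Restriction to direct sums shows
that the hypothesis on $W'$ holds for both, and so does the conclusion. By (C),
every $V\in R(t\alpha)$ has a subrepresentation of dimension $t\kappa$. We conclude
by multiplicativity.

Suppose that stable points exist and $\la\alpha,\alpha\ra\geq0$. Let $V,V'$ be a
general pair in $R(\alpha)$. Either they are nonisomorphic and $\Hom(V,V')=0$, or
there is an open orbit. In both cases $\Ext(V,V')=0$. By (C), every representation
of dimension $t\alpha$ is filtered by representations of dimension $\alpha$, and we
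conclude again.

From now on stable points exist and $\la\alpha,\alpha\ra<0$. Replace $W$ and $W'$
by the direct sums of their $\alpha$-stable Jordan--H\"older factors. This changes
the functions $c(\cdot,W)$, $c(\cdot,W')$ only by constants, so Corollary 2.2
remains valid for $\alpha$ and $2\alpha$. Write $\Theta=\Theta_W(\alpha)$ and
$\Theta_2=\Theta_W(2\alpha)$. Let $Y_1,\dots,Y_l$ be the components of $\Theta$
meeting $R^{ss}(\alpha)$, and $Y$ the set of stable smooth points of $\Theta$. At a
smooth point $V$ of $\Theta$ or $\Theta_2$, write $\adj d^V_W=f_V\otimes g_V$ and
$\adj d^V_{W'}=f'_V\otimes g'_V$. If $l=0$, Steps 2 and 3 are not needed.

\medskip
{\it Step 2: there are a smooth point $V_0$ of $\Theta_2$ and a dense open set
$Y'\subset Y$ such that}
$$g_{V_0}\circ f_V\neq0\quad\hbox{and}\quad g_V\circ f_{V_0}\neq0
\qquad(V\in Y').\eqno(2.4)$$

The sums $V\oplus V'$ with $V\in Y_i$, $V'\in R(\alpha)$ lie in some component
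$Z_i=\{z_i=0\}$ of $\Theta_2$. We claim that all the $Z_i$ coincide.

Suppose $Z_1\neq Z_2$, and take $V_i\in Y_i\cap Y$. Both divisors contain
$V_1\oplus V_2$. Let $T$ be a component of $Z_1\cap Z_2$ through this point. It has
codimension $2$ and consists of singular points of $\Theta_2$. By Corollary 2.2(ii)
it has no stable point. Since $V_1$ and $V_2$ are stable, every non-stable $V$ in a
neighborhood of $V_1\oplus V_2$ has a subrepresentation $K$ of dimension $\alpha$,
with $K$ and $V/K$ semistable.

The weight of $z_i$ vanishes on $2\alpha$, hence on $\alpha$. Therefore
$z_i(V)=z_i(K\oplus V/K)$ in adapted bases. On
$R^{ss}(\alpha)\times R^{ss}(\alpha)$, the function $(z_1z_2)(K\oplus K')$ divides
$c(K,W)c(K',W)$, whose divisor is reduced. So the common zeros of $z_1$ and $z_2$
there have codimension at least $2$. The variety of all pairs $K\subset V$ has
dimension $\dim R(2\alpha)+\la\alpha,\alpha\ra$, and $K$, $V/K$ vary freely in it.
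Thus
$$\dim T\leq\dim R(2\alpha)+\la\alpha,\alpha\ra-2\leq\dim R(2\alpha)-3,$$
a contradiction. The claim follows; write $Z=Z_i$.

For each $i$ fix $V_i\in Y_i\cap Y$. The sum $V_i\oplus V_*$ is a smooth point of
$\Theta_2$ on $Z$, at which $f$ and $g$ are multiples of $(f_{V_i},0)$ and
$(g_{V_i},0)$. By (1.2), the inequalities (2.4) hold for $V_0=V_i\oplus V_*$ and
$V=V_i$. They are open conditions and $Z$ is irreducible. So a general $V_0\in Z$
satisfies them for all the $V_i$ at once, and then for a dense open set of
$V\in Y$.

\medskip
{\it Step 3: the pairings.} Let $V_1,V_2\in Y'$ and $V_3=V_0$, and take indices
modulo $3$. Deform $V_1\oplus V_2\oplus V_3\in R(4\alpha)$ by off-diagonal blocks
$\eta_i\in C^1(V_i,V_{i+1})$. The matrix (1.1) then has diagonal blocks
$d_i=d^{V_i}_W$ and off-diagonal blocks $n_i:f\mapsto-f\eta_i$. The part of its
determinant which is linear in each $\eta_i$ is, up to sign,
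$${\rm tr}\,(\adj d_1\cdot n_1\cdot\adj d_2\cdot n_2\cdot\adj d_3\cdot n_3)
=-\prod_{i=1}^3g_{V_i}(f_{V_{i+1}}\eta_i).$$
(For invertible $d_i$ this is the expansion of $\det(1+d^{-1}n)$, and the general
case follows by continuity.) The hypothesis on $R(4\alpha)$ therefore gives a
constant $u\neq0$ with
$$g_{V_1}f_{V_2}\otimes g_{V_2}f_{V_0}\otimes g_{V_0}f_{V_1}
=u\;g'_{V_1}f'_{V_2}\otimes g'_{V_2}f'_{V_0}\otimes g'_{V_0}f'_{V_1}.\eqno(2.5)$$
For $V_1=V_2=V$ the left side is nonzero, by (1.2) and (2.4). So there are nonzero
scalars $a_V,b_V$ with $g'_{V_0}f'_V=a_V\,g_{V_0}f_V$ and
$g'_Vf'_{V_0}=b_V\,g_Vf_{V_0}$. Substituting in (2.5), we obtain
$$g_{V_1}\circ f_{V_2}=(u\,a_{V_1}g'_{V_1})\circ(b_{V_2}f'_{V_2})
\qquad(V_1,V_2\in Y').\eqno(2.6)$$

\medskip
{\it Step 4: conclusion.} Write $W=S\oplus E$, where $S$ is the sum of those
$\alpha$-stable summands $S_j$ for which $c(\cdot,S_j)$ has a zero on
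$R^{ss}(\alpha)$, and $E$ is the sum of the others. Write $W'=S'\oplus E'$ in the
same way. For $V\in Y'$, the maps $f_V$ and $g_V$ involve just one summand $S_j$.

A semistable $V$ has no projective summand $P\neq0$, since $\la P,\beta\ra>0$ for
sincere $\beta$. By (E) and Corollary 2.2(iii), Lemma 2.3 applies to each $S_j$
with $\Omega=R^{ss}(\alpha)$. Hence in
$$\bigoplus_{V\in Y'}V\ \xrightarrow{\ (f_V)\ }\ S\
\xrightarrow{\ (g_V)\ }\ \prod_{V\in Y'}\tau V$$
the first map is onto and the second is injective. So $S$ is isomorphic to the
image of the matrix $(g_{V_1}\circ f_{V_2})$. The same holds for $S'$, and (2.6)
gives $S\simeq S'$.

It follows that $E$ and $E'$ have the same dimension vector $\delta$. The function
$c(\cdot,E)$ has no zero on $R^{ss}(\alpha)$, so $\alpha\circ\delta=1$ by (E). By
(B), the nonzero functions $c(\cdot,E)$ and $c(\cdot,E')$ are proportional on every
$R(t\alpha)$. Multiplying by $c(\cdot,S)$ completes the proof. $\Box$

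\head{\S 3. A proof of Theorem 0.1}

Let $N=2n$ and $\epsilon=1$ if $G$ is symplectic, and let $N=2n+1$ and
$\epsilon=-1$ if $G$ is orthogonal. Denote by $(\,,\,)$ the invariant form on
$\C^N$. A flag $F$ is called isotropic if $F_{N-d}=F_d^\perp$ for all its members.

In a), we prove a transversality statement for general isotropic flags. In b), we
deduce Theorem 0.1. Some complements are collected in c).

\head{a) General isotropic flags}

For general isotropic flags, Belkale and Kumar [BK] showed that Schubert varieties
in an ordinary Grassmannian meet properly. Sottile [So] showed that they are
transverse along a dense open subset of each component. We need transversality at
every point.

\stmt{Proposition 3.1.} {\it Let $F^1,\dots,F^s$ be general complete isotropic
flags. In any Grassmannian of subspaces of $\C^N$, any $s$ Schubert cells defined
respectively by $F^1,\dots,F^s$ are transverse at all their common points.}

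\medskip
Put ${\bf n}(F)=\{A\in{\rm End}(\C^N):AF_d\subset F_{d-1}\hbox{ for all }d\}$. An
operator $A$ is self-adjoint if $(Av,w)=(v,Aw)$. For an isotropic subspace $J$ of
dimension $t$, let ${\cal A}(J)$ be the space of self-adjoint operators with image
in $J$. It is $\Lambda^2J$ if $\epsilon=1$ and $S^2J$ if $\epsilon=-1$, and has
dimension $t(t-\epsilon)/2$.

\stmt{Lemma 3.2.} {\it Let $A$ be self-adjoint of rank $k$, with $A^2=0$. The
complete isotropic flags $F$ with $A\in{\bf n}(F)$ form a set of codimension at
least $k(N-k)/2$.}

\medskip
{\it Proof.} The image $I$ of $A$ is isotropic. We treat separately each value of
the set $P=\{p:I\cap F_p\neq I\cap F_{p-1}\}$. Let $O$ be the set of indices $j$
such that neither $j$ nor $N+1-j$ belongs to $P$. Put
$$\nu(j)=\#\{p\in P:p<j\},\qquad
b=\#\{(p,q)\in P^2:p<q,\ p+q\leq N\}.$$
Choose a basis $(e_j)$ adapted to $F$, with $(e_i,e_j)\neq0$ exactly when
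$i+j=N+1$, such that the $e_p$, $p\in P$, span $I$.

The tangent space at $I$ to the isotropic Grassmannian is an extension of $S^2I^*$
(if $\epsilon=1$) or $\Lambda^2I^*$ (if $\epsilon=-1$) by $\Hom(I,I^\perp/I)$.
Counting the weight vectors normal to the Borel orbit of $I$, we find that the
flags in position $P$ have codimension
$$\sum_{j\in O}\nu(j)+b+{1+\epsilon\over2}\,\nu(n+1).$$
An element $\sum a_{pq}e_p\otimes e_q$ of ${\cal A}(I)$ lies in ${\bf n}(F)$
exactly when $a_{pq}=0$ for $p+q>N$. So ${\cal A}(I)\cap{\bf n}(F)$ has dimension
$b+{1-\epsilon\over2}\nu(n+1)$. The stabilizer of $I$ in $G$ is transitive on the
elements of rank $k$ in ${\cal A}(I)$, which form an open set. Hence the flags in
position $P$ with $A\in{\bf n}(F)$, if there are any, have codimension
$$\sum_{j\in O}\nu(j)+\epsilon\,\nu(n+1)+{k(k-\epsilon)\over2}.\eqno(3.1)$$

As the matrix $(a_{pq})$ of $A$ is invertible, some permutation $\sigma$ of $P$
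satisfies $p+\sigma(p)\leq N$ for all $p$. For any $j$, each $p$ then has $p<j$ or
$\sigma(p)<N+1-j$. Thus
$$\nu(j)+\nu(N+1-j)\geq k.\eqno(3.2)$$
The set $O$ has $N-2k$ elements and is stable under $j\mapsto N+1-j$. If
$\epsilon=1$, (3.2) gives $\sum_O\nu\geq(N-2k)k/2$ and $\nu(n+1)\geq k/2$. If
$\epsilon=-1$, then $n+1\in O$, and (3.2) gives
$\sum_O\nu-\nu(n+1)\geq(N-2k-1)k/2$. In both cases (3.1) is at least $k(N-k)/2$.
$\Box$

\medskip
{\it Proof of Proposition 3.1.} Let ${\cal F}$ be the variety of $s$-tuples of
complete isotropic flags. Suppose that, for some choice of cells, the pairs $(F,U)$
such that $U$ is a non-transverse common point dominate ${\cal F}$. By generic
smoothness, at a general pair of a dominating component every tangent vector of
${\cal F}$ lifts to that component.

Non-transversality gives conormal vectors $A_i\in\Hom(\C^N/U,U)$ to the cells, not
all zero, with
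$$A_i\in{\bf n}(F^i),\qquad A_iA_j=0,\qquad\sum_iA_i=0.\eqno(3.3)$$
Let $\xi_1,\dots,\xi_s$ lie in the Lie algebra ${\bf g}$ of $G$. A lift of the
corresponding tangent vector is a tangent vector $v$ at $U$ such that
$v-\xi_i\cdot U$ is tangent to the $i$-th cell for each $i$. Pairing with the $A_i$
and summing, we get $\sum_i{\rm tr}(A_i\xi_i)=0$. So each $A_i$ is orthogonal to
${\bf g}$, that is, self-adjoint.

It suffices to show that the pairs $(F,A)$, with $A\neq0$ self-adjoint and
satisfying (3.3), form a set of dimension at most $\dim{\cal F}$. Since $A$ can be
rescaled, this set then cannot dominate ${\cal F}$.

The space $J=\sum_i\im A_i$ is isotropic. Fix its dimension $t$ and the ranks $k_i$
of the $A_i$. The spaces $J$ form a variety of dimension
$t(N-2t)+t(t+\epsilon)/2$. The elements of rank $k$ in ${\cal A}(J)$ form a
$GL(J)$-orbit of dimension $k(t-k)+k(k-\epsilon)/2$. The sum map from the product
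of these orbits to ${\cal A}(J)$ is a submersion wherever the images span $J$.
Indeed, a form in ${\cal A}(J)^*$ which kills the tangent space to the orbit of
$A_i$ has $\im A_i$ in its radical. So the tuples $A$ form a set of dimension at
most
$$t(N-2t+\epsilon)+{1\over2}\sum_ik_i(2t-k_i-\epsilon).$$
By Lemma 3.2, the pairs $(F,A)$ form a set of dimension at most
$$\dim{\cal F}+(N-2t+\epsilon)\Big(t-{1\over2}\sum_ik_i\Big).\eqno(3.4)$$
We have $N-2t+\epsilon\geq0$. Finally we use Scott's argument [Sc]. In the complex
$J^*\to\bigoplus_i\im A_i\to J$ the second map is onto, and the first is injective
by self-adjointness. Hence $\sum_ik_i\geq2t$, and (3.4) is at most $\dim{\cal F}$.
$\Box$

\head{b) Passing to the quotient}

Let $\mu^i=(\lambda^i_1,\dots,\lambda^i_n,0,-\lambda^i_n,\dots,-\lambda^i_1)$,
where the middle zero is omitted if $N$ is even. Call $d$ a jump of $\mu^i$ if
$\mu^i_d>\mu^i_{d+1}$. Let $\widetilde X$ be the variety of $s$-tuples of partial
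flags in $\C^N$, the $i$-th having one member $F^i_d$ for each jump $d$ of $\mu^i$.
Put
$$\widetilde L=\bigotimes_{i,d}(\det F^i_d)^{-(\mu^i_d-\mu^i_{d+1})}.$$
Then $X\subset\widetilde X$ is the locus of isotropic flags, and
$\widetilde L|_X=L^2$.

Let $Q$ be the star-shaped quiver with center $o$ and a vertex $(i,d)$ for each
jump, the arrows pointing towards $o$. A point $x\in\widetilde X$ defines a
representation $W_x$ by the inclusions of its subspaces. Its dimension vector
$\beta$ is sincere. Set
$$\alpha_{(i,d)}=\mu^i_1-\mu^i_{d+1},\qquad\alpha_o=\sum_i\mu^i_1.\eqno(3.5)$$
The weight $\la\alpha,\cdot\ra$ equals $\mu^i_d-\mu^i_{d+1}$ at $(i,d)$ and
$\sum_i\mu^i_N$ at $o$. In particular $\la\alpha,\beta\ra=\sum_{i,j}\mu^i_j=0$. As
in [DW1], the semi-invariants of weight $\la t\alpha,\cdot\ra$ are the
$SL(N)$-invariant sections of $\widetilde L^t$. By (A), these are spanned by the
sections $x\mapsto c(V,W_x)$ with $V\in R(t\alpha)$. Let $\widetilde M$ be the
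quotient of $\widetilde X$ by $SL(N)$ with respect to $\widetilde L$.

\stmt{Lemma 3.3.} {\it For general $x\in X$, the representation $W=W_x$ is
transverse.}

\medskip
{\it Proof.} Let $U\subset W$, and let $\overline U\supset U$ be given by
$\overline U_o=U_o$ and $\overline U_{(i,d)}=U_o\cap F^i_d$. The arrows of
$\overline U$ are injective. So for any $C$ and any $\eta\in C^1(\overline U,C)$,
the equation $d^{\overline U}_Cf=\eta$ can be solved on each arm separately, from
the outer end inwards. The only issue is to make the values at $o$ agree.

For $C=\overline U/U$ we have $C_o=0$, so $\Ext(\overline U,\overline U/U)=0$. For
$C=W/\overline U$, the value at $o$ coming from the $i$-th arm can be changed by
any $\varphi\in\Hom(U_o,\C^N/U_o)$ with
$\varphi(U_o\cap F^i_d)\subset(F^i_d+U_o)/U_o$ for all jumps $d$. Refine the flags
to general complete isotropic flags. These $\varphi$ include the tangent space to
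the $i$-th Schubert cell through $U_o$. By Proposition 3.1 the values can be made
to agree, so $\Ext(\overline U,W/\overline U)=0$.

It follows that $\Ext(\overline U,W/U)=0$, and $\Ext(U,W/U)$ is a quotient of this
space. $\Box$

\stmt{Lemma 3.4.} {\it Every $G$-semistable point of $X$ is $SL(N)$-semistable, and
the induced map $M\to\widetilde M$ is injective.}

\medskip
{\it Proof.} Choose a Hermitian metric on $\C^N$ such that $(\,,\,)$ corresponds to
an antiunitary map $j$ with $j^2=\pm1$. Let $H_i(x)$ be the Hermitian operator with
eigenvalues $\mu^i$ and eigenflag $F^i$. Up to a constant, $\sum_iH_i$ is the
moment map of $SU(N)$ on $\widetilde X$. On $X$ the $H_i$ anticommute with $j$, so
they lie in ${\bf g}$, and $\sum_iH_i$ is also the moment map of $G\cap U(N)$.

By the Kempf--Ness theorem [Ki], a point is semistable if and only if its orbit
closure meets the zero level, and each quotient is the zero level modulo the
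compact group. The first assertion follows.

For the second, let the tuples $(H_i)$, $(H_i')$ of two points of $X$ be unitarily
conjugate. Their space of intertwiners is stable under the antilinear involution
$g\mapsto jgj^{-1}$. Hence it contains an invertible element commuting with $j$.
The unitary part of this element is an intertwiner which preserves $(\,,\,)$. It
lies in $G$, after a change of sign if $N$ is odd. $\Box$

\medskip
{\it Proof of Theorem 0.1.} Let $x\in X$ be general. It is $G$-semistable, so by
Lemma 3.4 we have $c(V,W_x)\neq0$ for some $t\geq1$ and $V\in R(t\alpha)$. Thus
$R^{ss}(t\alpha)\neq\emptyset$. Then $R^{ss}(\alpha)\neq\emptyset$ as well.
Otherwise there would be a $\kappa$ with $\la\kappa,\beta\ra<0$ such that every
point of $R(\alpha)$ has a subrepresentation of dimension $\kappa$, and (C) would
give a contradiction. By Lemma 3.3, Theorem 1.1 applies to $W_x$.

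The sections $c(V,\cdot)$ with $V\in R(4\alpha)$ restrict to elements of
$H^0(X,L^8)^G$, and they do not all vanish at $x$. Suppose that the linear system
$H^0(X,L^8)^G$ is defined at $x'\in X$ and sends $x$ and $x'$ to the same point.
Then $c(\cdot,W_{x'})$ is a nonzero multiple of $c(\cdot,W_x)$ on $R(4\alpha)$. By
Theorem 1.1, this holds on every $R(t\alpha)$. So $x$ and $x'$ have the same image
in $\widetilde M$, and by Lemma 3.4 the same image in $M$.

The rational map of $M$ is thus injective on a dense open set. In characteristic
zero it is therefore birational onto its image. This image lies in a projective
space of dimension $m(8)-1$, which gives (0.3). $\Box$

\head{c) Complements}

For $Spin(2n+1)$, the doubled weights are weights of $SO(2n+1)$. So Theorem 0.1
holds with $L^{16}$. For $SL(N)$ and weights whose sum lies in the root lattice,
normalize the $\mu^i$ to have total sum zero and work on $\widetilde X$. Kleiman's
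theorem replaces Proposition 3.1, and $\widetilde L^4$ is birational.

The value $m(1)$ does not bound the degree. Recall that
$$N_{\lambda,\mu,\nu}=\sum_{\xi,\eta,\zeta}
c^\lambda_{\xi,\eta}\,c^\mu_{\eta,\zeta}\,c^\nu_{\zeta,\xi},$$
and take $\lambda=\mu=\nu=(1^{2a})$. For a rectangle, a Littlewood--Richardson
coefficient is $1$ if the two lower partitions are complementary in it, and $0$
otherwise. So $m(t)$ counts the self-complementary partitions in a $2a\times t$
rectangle:
$$m(t)={a+\lfloor t/2\rfloor\choose a}.\eqno(3.6)$$
Here $m(1)=1$ and the degree is $a$. We do not know whether $8$ is the smallest
admissible dilation.

For $SO(2n)$, Proposition 3.1 is false: two general maximal isotropic subspaces,
taken from suitable families, meet in a line. Theorem 0.1 for these groups is not
settled here.

\head{References}

\small
\noindent[ARS] M. Auslander, I. Reiten and S. Smal\o, {\it Representation Theory of
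Artin Algebras.} Cambridge Univ. Press, 1995.

\noindent[B] P. Belkale, Geometric proofs of Horn and saturation conjectures.
{\it J. Algebraic Geom.} 15 (2006), 133--173.

\noindent[BDF] P. Belmans, C. Damiolini, H. Franzen, V. Hoskins, S. Makarova and
T. Tajakka, Projectivity and effective global generation of determinantal line
bundles on quiver moduli. arXiv:2210.00033.

\noindent[BK] P. Belkale and S. Kumar, Eigencone, saturation and Horn problems for
symplectic and odd orthogonal groups. {\it J. Algebraic Geom.} 19 (2010),
199--242.

\noindent[BKR] P. Belkale, S. Kumar and N. Ressayre, A generalization of Fulton's
conjecture for arbitrary groups. {\it Math. Ann.} 354 (2012), 401--425.

\noindent[DW1] H. Derksen and J. Weyman, Semi-invariants of quivers and saturation
for Littlewood--Richardson coefficients. {\it J. Amer. Math. Soc.} 13 (2000),
467--479.

\noindent[DW2] H. Derksen and J. Weyman, The combinatorics of quiver
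representations. {\it Ann. Inst. Fourier} 61 (2011), 1061--1131.

\noindent[EP] E. Esteves and M. Popa, Effective very ampleness for generalized
theta divisors. {\it Duke Math. J.} 123 (2004), 429--444.

\noindent[GOY] S. Gao, G. Orelowitz and A. Yong, Newell--Littlewood numbers.
arXiv:2005.09012.

\noindent[GPS] A. Garber, I. Pak and Z. Slonim, On stretched Kostka polynomials.
arXiv:2611.18973.

\noindent[I] C. Ikenmeyer, Small Littlewood--Richardson coefficients.
{\it J. Algebraic Combin.} 44 (2016), 1--29.

\noindent[K] A. D. King, Moduli of representations of finite-dimensional algebras.
{\it Quart. J. Math.} 45 (1994), 515--530.

\noindent[Ki] F. C. Kirwan, {\it Cohomology of Quotients in Symplectic and
Algebraic Geometry.} Princeton Univ. Press, 1984.

\noindent[KM] M. Kapovich and J. Millson, A path model for geodesics in Euclidean
buildings and its applications to representation theory. {\it Groups Geom. Dyn.}
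2 (2008), 405--480.

\noindent[KT] K. Koike and I. Terada, Young-diagrammatic methods for the
representation theory of the classical groups of type $B_n$, $C_n$, $D_n$.
{\it J. Algebra} 107 (1987), 466--511.

\noindent[KTT] R. C. King, C. Tollu and F. Toumazet, Stretched
Littlewood--Richardson and Kostka coefficients. In {\it Symmetry in Physics},
Amer. Math. Soc., 2004, 99--112.

\noindent[KTW] A. Knutson, T. Tao and C. Woodward, The honeycomb model of
$GL_n(\C)$ tensor products II. {\it J. Amer. Math. Soc.} 17 (2004), 19--48.

\noindent[LP] L. Le Bruyn and C. Procesi, Semisimple representations of quivers.
{\it Trans. Amer. Math. Soc.} 317 (1990), 585--598.

\noindent[S1] A. Schofield, Semi-invariants of quivers. {\it J. London Math. Soc.}
43 (1991), 385--395.

\noindent[S2] A. Schofield, General representations of quivers. {\it Proc. London
Math. Soc.} 65 (1992), 46--64.

\noindent[Sa] S. V Sam, Symmetric quivers, invariant theory, and saturation
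theorems for the classical groups. {\it Adv. Math.} 229 (2012), 1104--1135.

\noindent[Sc] L. L. Scott, Matrices and cohomology. {\it Ann. of Math.} 105 (1977),
473--492.

\noindent[Sh] C. Sherman, Quiver generalization of a conjecture of King, Tollu, and
Toumazet. {\it J. Algebra} 480 (2017), 487--504.

\noindent[So] F. Sottile, General isotropic flags are general (for Grassmannian
Schubert calculus). arXiv:0801.2611.

\noindent[SV] A. Schofield and M. Van den Bergh, Semi-invariants of quivers for
arbitrary dimension vectors. {\it Indag. Math.} 12 (2001), 125--138.

\end{document}
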